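\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\tribar}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\closeremark}{\hfill$\triangleleft$}

\begin{document}

\title{Almost Reduction and Renormalization of Critical Cocycles}
\author{Claude}
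\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an analytic $\SL(2,\R)$-cocycle of acceleration $\omega\ge1$ over any irrational rotation is almost conjugate to a trigonometric polynomial of degree $\omega$, whose size is bounded in terms of $\omega$ and the Lyapunov exponent alone. For almost every frequency the conjugacy is exact. We deduce that renormalization has a bounded finite-dimensional attractor whose basin consists precisely of the critical cocycles of acceleration $\omega$. The existence of a critical attractor was predicted by Avila. The proof starts from a holomorphic version of the Bochi--Navas conjugation by a Lyapunov norm.
\end{abstract}

\section{From positive acceleration to trigonometric polynomials}

\subsection{Basic definitions}

We write $z=x+iy$ and call $y$ the \emph{height} of $z$. For $0<h\le\infty$, let $S_h=\{|y|<h\}$ and $\|f\|_h=\sup_{S_h}\|f\|$. A map $f$ is \emph{periodic} if $f(z+1)=f(z)$, and \emph{real} if $f(\bar z)=\overline{f(z)}$. Matrices carry the operator norm, so $\|M^{-1}\|=\|M\|$ in $\SL(2,\C)$. The rotation by the (possibly complex) angle $2\pi\theta$ is denoted by $R_\theta$.

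A \emph{cocycle} on $S_h$ over an irrational frequency $\alpha>0$ is a real periodic holomorphic map $A\colon S_h\to\SL(2,\C)$. We abbreviate $f(z+\alpha)$ to $f_+(z)$. The products $A^n(z)$, $n\in\Z$, are defined by $A^0=I$ and $A^{n+1}(z)=A(z+n\alpha)A^n(z)$.

A \emph{conjugacy} on $S_r$ is a real holomorphic map $B\colon S_r\to\SL(2,\C)$ such that $B(z+1)=\pm B(z)$. It acts on cocycles by
$$B\cdot A=B_+AB^{-1}.$$
We work projectively and do not distinguish $A$ from $-A$. Only the class of $\alpha$ modulo $1$ then matters. We say that $A$ is \emph{almost conjugate} to $P$ on $S_h$ if, for all $r<h$ and $\eps>0$, some conjugacy $B$ on $S_r$ satisfies $\|B\cdot A-P\|_r<\eps$.

The \emph{Lyapunov exponent at height $y$} is
$$L(y)=L_A(y)=\lim_{n\to+\infty}\frac1n\log\sup_x\|A^n(x+iy)\|.$$
By unique ergodicity it agrees with the usual averaged exponent \cite{Fu}. We will use three known facts.
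\begin{itemize}
\item[(F1)] $L$ is even, convex and piecewise affine, with slopes in $2\pi\Z$ \cite[Theorem~5]{Av2}.
\item[(F2)] If $L$ is positive and affine near $y$, then $A$ is uniformly hyperbolic on the line of height $y$ \cite[Theorem~6]{Av2}. Near such a line, the unstable and stable directions $E^u$, $E^s$ depend holomorphically on $z$ and continuously on $A$.
\item[(F3)] For fixed $\alpha$, the number $L_A(y)$ is continuous under locally uniform convergence of $A$ on $S_h$ \cite{BJ,JKS}.
\end{itemize}

\subsection{Positive acceleration and its consequences}

We say that $A$ has \emph{type $(\ell,\omega)$ on $S_h$} if
$$L_A(y)=\ell+2\pi\omega|y|\quad\text{for } |y|<h.$$
By (F1), every cocycle has a type on some strip. Here $\ell\ge0$ is its Lyapunov exponent and the integer $\omega\ge0$ is its \emph{acceleration}. A cocycle with $\omega\ge1$ is \emph{critical} if $\ell=0$, and \emph{supercritical} if $\ell>0$.

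For $\omega\ge1$, let $\cP(\alpha,\ell,\omega)$ be the set of cocycles $P$ over $\alpha$ that have type $(\ell,\omega)$ on the whole plane and satisfy
\begin{equation}\label{e.bound}
\|P(z)\|\le C_\omega\,e^{\ell+2\pi\omega|y|}.
\end{equation}
The constant $C_\omega\ge7$ will be fixed in Proposition~\ref{p.apriori}, and it depends on $\omega$ only. The elements of $\cP(\alpha,\ell,\omega)$ are trigonometric polynomials of degree $\omega$. By (F3), they form a compact set. Finally, let
$$\beta(\alpha)=\limsup_{k\to+\infty}\,-\frac1k\log\dist(k\alpha,\Z),$$
which vanishes for almost every $\alpha$.

\begin{theorem}\label{t.normal}
Let $A$ be a cocycle over $\alpha$, of type $(\ell,\omega)$ on $S_h$, with $\omega\ge1$.
\begin{enumerate}
\item $A$ is almost conjugate on $S_h$ to an element of $\cP(\alpha,\ell,\omega)$.
\item If $\beta(\alpha)<2\pi h$, then $A$ is conjugate on $S_{h-\beta(\alpha)/2\pi}$ to an element of $\cP(\alpha,\ell,\omega)$.
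\end{enumerate}
\end{theorem}

The threshold $2\pi h$ cannot be raised; see Remark~\ref{r.sharp}. Since \eqref{e.bound} is uniform in $\alpha$, the theorem yields an attractor for the renormalization of critical cocycles. This is the subject of Section~\ref{s.renorm}.

\medskip

Cocycles with $\omega=0$ are almost conjugate to constants. This is elementary in the uniformly hyperbolic case $\ell>0$, and for $\ell=0$ it is Avila's almost reducibility theorem \cite{Av3,Av4}. Theorem~\ref{t.normal} gives finite-dimensional models for all the remaining cocycles. Models with nonzero acceleration were previously obtained in settings with an invariant metric: see Avila and Krikorian \cite{AK2} for cocycles that are $L^2$-conjugate to rotations, and Hou, Pan and Zhou \cite{HPZ} for $\mathrm{SO}(3)$-cocycles.

\medskip

Our starting point is the method of Bochi and Navas \cite{BN}. They build a Lyapunov norm for which a continuous cocycle is nearly conformal on each bundle of a dominated splitting, and they pass from norms to conjugacies by taking the square root of the metric. The metric may be enormously distorted, but the distortion never enters the estimates. We do the same on the two boundary lines of a strip, with a holomorphic factor in place of the square root. The maximum principle then bounds the conjugated cocycle inside the strip, and reflection in the boundary widens the strip (\S\ref{ss.lyap}). On a very wide strip, this rough bound can be improved to \eqref{e.bound} (\S\ref{ss.apriori}).

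\subsection{Conjugation by Lyapunov norms}\label{ss.lyap}

We need the one-dimensional case of a theorem of Donaldson \cite[Theorem~1]{Do}: \emph{for a holomorphic vector bundle over a compact Riemann surface with nonempty boundary, every smooth Hermitian metric over the boundary extends uniquely to a smooth flat Hermitian metric.} On the disc this is the Wiener--Masani factorization \cite{WM}. Its use together with the maximum principle is familiar from interpolation theory \cite{CS}.

\begin{lemma}\label{l.factor}
Let $\tau>0$, and let $\Phi$ be a real holomorphic $\SL(2,\C)$-valued map defined near $\overline{S_Y}$. On the line $y=Y$, let $H$ be a smooth positive Hermitian matrix function with $\det H=1$ and $\Phi(z)^*H(z+\tau)\Phi(z)=H(z)$. Then there are $\theta\in[-\frac12,\frac12]$ and a real holomorphic map $W\colon S_Y\to\SL(2,\C)$, continuous up to the boundary, such that
$$W^*W=H\ \text{ on } y=Y,\qquad W(z+\tau)\Phi(z)=R_\theta W(z).$$
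\end{lemma}

\begin{proof}
The identification $(z,v)\sim(z+\tau,\Phi(z)v)$ defines a bundle over the annulus $\overline{S_Y}/\tau\Z$. Define $H$ on the lower boundary by $H(\bar z)=\overline{H(z)}$, and take the flat extension. By uniqueness, it has the same symmetry. The function $\log\det H$ is harmonic on the annulus and vanishes on its boundary, so $\det H=1$.

A parallel orthonormal frame over the strip gives $H=W^*W$ with $W$ holomorphic. Normalize it by $W(0)=H(0)^{1/2}$. Then $\det W=1$. Two holomorphic factors of $H$ differ by a constant unitary matrix on the left. Comparing $W(z)$ with $\overline{W(\bar z)}$ shows that $W$ is real. Comparing it with $W(z+\tau)\Phi(z)$ gives the rotation $R_\theta$.
\end{proof}

In the rest of this section, $A$ has type $(\ell,\omega)$ on $S_h$, with $\omega\ge1$. By (F2), the bundles $E^u$ and $E^s$ are defined for $0<y<h$. Holomorphic line bundles over an annulus are trivial, so there is a periodic holomorphic map $T$ into $\SL(2,\C)$ whose columns $u$, $s$ span $E^u$, $E^s$. We call $T$ a \emph{frame}. Its \emph{multiplier} $\mu$ is defined by
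$$T_+^{-1}AT=\diag(\mu,\mu^{-1}).$$
The mean of $\log|\mu|$ on the line of height $y$ is $L(y)$. Hence
\begin{equation}\label{e.mu}
\mu(z)=\lambda\exp\Big(-2\pi i\omega z+\sum_{k\ne0}\varphi_ke^{2\pi ikz}\Big),\qquad|\lambda|=e^\ell.
\end{equation}

\begin{proposition}\label{p.lyap}
Let $0<Y<h$ and $\eps>0$. There are $\theta\in[-\frac12,\frac12]$ and a conjugacy $B$ on $S_Y$, continuous up to the boundary, with the following properties. Put $W=R_{\theta z}B$ and $\tilde A=W_+AW^{-1}$, and let $\Pi$ be the projection onto $WE^u$ along $WE^s$. Then, on the line $y=Y$,
\begin{equation}\label{e.boundary}
\Pi^*=\Pi,\qquad\tilde A^*\tilde A=\sigma^2\Pi+\sigma^{-2}(I-\Pi),\qquad|\log\sigma-L(Y)|<\eps,
\end{equation}
for some positive function $\sigma$. Moreover,
\begin{equation}\label{e.rough}
\|\tilde A\|_Y\le e^{L(Y)+\eps},\qquad\|B\cdot A\|_Y\le e^{L(Y)+\eps+2\pi Y}.
\end{equation}
\end{proposition}

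\begin{proof}
As in \cite{BN}, for $z$ of height $Y$ and $v\in E^u(z)$ we set
$$\tribar{v}^2=\sum_{n\in\Z}e^{-\eps|n|}\,e^{-2nL(Y)}\,\|A^n(z)v\|^2.$$
By unique ergodicity, the series converges uniformly on unit vectors. The cocycle multiplies this norm by a factor between $e^{L(Y)-\eps/2}$ and $e^{L(Y)+\eps/2}$. Approximate the norm by a smooth one, for which the factor $\sigma$ satisfies $|\log\sigma-L(Y)|<\eps$. Extend it to the Hermitian metric $H$ of determinant $1$ that makes $E^u$ and $E^s$ orthogonal.

Lemma~\ref{l.factor}, with $\tau=1$ and $\Phi=I$, provides $W$ and $\theta$, and $B=R_{-\theta z}W$ is periodic. On the line $y=Y$, the map $W$ is an isometry from $H$ to the standard metric. This gives \eqref{e.boundary}. The function $\|\tilde A\|$ is subharmonic, periodic and symmetric about the real axis, so the maximum principle gives the first bound in \eqref{e.rough}. The second follows from $\|R_{\theta z}\|\le e^{\pi|y|}$.
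\end{proof}

\begin{lemma}\label{l.double}
Let $0<Y<h$. There is a cocycle $A'$ of type $(\ell,\omega)$ on $S_{2Y}$ that is a locally uniform limit, on $S_Y$, of conjugates of $A$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p.lyap} with $\eps=1/n$. By \eqref{e.rough}, along a subsequence we have $\theta_n\to\theta$ and $\tilde A_n\to\tilde A$ locally uniformly on $S_Y$. Then $B_n\cdot A$ converges to
$$A'=R_{-\theta(z+\alpha)}\tilde AR_{\theta z},$$
which has type $(\ell,\omega)$ on $S_Y$ by (F3). By (F2), the projections $\Pi_n$ converge locally uniformly on $0<y<Y$.

Let $z^\sharp=\bar z+2iY$. By \eqref{e.boundary}, the formula $\Pi_n(z)=\Pi_n(z^\sharp)^*$ extends $\Pi_n$ holomorphically to $0<y<2Y$. The norms $\|\Pi_n\|$ are periodic, so the maximum principle bounds them uniformly near $y=Y$. Thus $\Pi_n$ converges on $0<y<2Y$ to a holomorphic rank-one projection $\Pi$.

For $Y\le y<2Y$, define
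$$\hat A_n(z)=\big(\tilde A_n(z^\sharp)^*\big)^{-1}\Big(e^{2L(Y)}\Pi_n(z)+e^{-2L(Y)}\big(I-\Pi_n(z)\big)\Big).$$
These maps are holomorphic and convergent for $Y<y<2Y$. They are continuous and uniformly bounded down to the line $y=Y$. On that line, $\hat A_n-\tilde A_n\to0$ uniformly, by \eqref{e.boundary}. Take a rectangle crossing the line, and add Cauchy's formulas for $\tilde A_n$ on its lower part and for $\hat A_n$ on its upper part. The contribution of the common side tends to $0$. Hence $\tilde A$ and $\lim\hat A_n$ are holomorphic continuations of each other.

By symmetry, $A'$ extends to $S_{2Y}$. By analytic continuation it is a cocycle there, and on $0<y<2Y$ it preserves the periodic splitting defined by $R_{-\theta z}\Pi R_{\theta z}$. So $A'$ is holomorphically diagonalizable on this band. The mean of $\log|\mu|$ for the first diagonal entry $\mu$ is affine in $y$. It equals $\ell+2\pi\omega y$ for $y<Y$, and therefore for $y<2Y$.
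\end{proof}

\subsection{A priori bounds}\label{ss.apriori}

We need two lemmas that do not involve the dynamics. Zeros of periodic functions are always counted modulo $1$ and with multiplicity.

Call a periodic holomorphic function $f$ \emph{$N$-tame} on $S_r$ if it has at most $N$ zeros in $S_r$, and there are at most $N$ \emph{exceptional heights} such that $f\ne0$ and $|f'/f|\le N$ at every point of $S_r$ whose height is at distance at least $1$ from all of them. Factoring a nonzero trigonometric polynomial shows that it is $N$-tame on $\C$, with $N$ depending only on its degree.

\begin{lemma}\label{l.tame}
For every $D$ there is $N$ with the following property. If $Y\ge8$ and $f$ is a periodic holomorphic function on $S_Y$ with $0<\|f\|_Y\le e^{DY}\|f\|_{Y/8}$, then $f$ is $N$-tame on $S_{Y/2}$.
\end{lemma}

\begin{proof}
Assume $\|f\|_Y=1$. Let $z_1,\dots,z_m$ be the zeros of $f$ in $S_{3Y/4}$, with heights $y_j$, and put
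$$b_j(z)=4\,|\sin\pi(z-z_j)|\exp(\pi y_jy/Y-\pi Y).$$
Then $b_j\ge1$ on $\partial S_Y$, while $b_j\le4e^{-7\pi Y/32}\le e^{-Y/2}$ on $\overline{S_{Y/8}}$. The periodic function $k=\sum_j\log b_j-\log|f|$ is superharmonic on $S_Y$ with nonnegative lower limits at the boundary, so $k\ge0$. It is harmonic on $S_{3Y/4}$.

At a point $z_0\in\overline{S_{Y/8}}$ where $|f|\ge e^{-DY}$, we have $0\le k(z_0)\le DY-mY/2$. Thus $m\le2D$ and $k(z_0)\le DY$. Harnack's inequality at scale $Y$ and periodicity give $k=O(DY)$ on $S_{5Y/8}$. Hence $|\nabla k|=O(D)$ on $S_{Y/2}$. Since $|\nabla\log b_j|\le7$ when $|y-y_j|\ge1$, the $y_j$ can be taken as exceptional heights.
\end{proof}

The second lemma is a real and uniform version of Birkhoff's factorization \cite{Bi}. The device of trivializing a bundle on the sphere by changing its exponents at the poles is classical; compare \cite{Bo}. Here the matrix $F$ may be singular inside the strip, and neither $F$ nor $T$ is controlled separately. Let
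$$\Delta(z)=\diag(e^{\pi iz},e^{-\pi iz}).$$

\begin{lemma}\label{l.glue}
Given $0<t_1<t<t_2$ and $M$, there is $M'$ with the following property. Let $F$ be a real periodic holomorphic $2\times2$ matrix function on $S_{t_2}$. Let $T$ be a periodic holomorphic map from $\Gamma=\{t_1<y<t_2\}$ to $\SL(2,\C)$, and assume that $\|(FT)^{\pm1}\|\le M$ on $\Gamma$. Then there are $j\in\Z$ and a conjugacy $B$ on $S_{t_2}$ such that $G=BT\Delta^j$ extends to a periodic holomorphic map on $y>t_1$, with $\|G\|\le M'$ for $y\ge t$.
\end{lemma}

\begin{proof}
Let $V_j$ be the real vector space of real holomorphic maps $v\colon S_{t_2}\to\C^2$ such that $v(z+1)=(-1)^jv(z)$ and the periodic map
$$\hat v=\Delta^{-j}T^{-1}v$$
extends holomorphically to $y>t_1$ and is bounded for $y\ge t$. In the coordinate $w=e^{2\pi iz}$, the transition matrix $T\Delta^j$ and its mirror image define a rank-two bundle on the Riemann sphere with trivial determinant. The space $V_j$ is a real form of its space of holomorphic sections. By Riemann--Roch, $2\le\dim V_j<\infty$.

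For $v,v'\in V_j$, the function $\det(v,v')=\det(\hat v,\hat v')$ extends to a bounded entire function, so it is a real constant. Similarly,
\begin{equation}\label{e.cross}
\det(v,v')=\det(\hat v,\Delta\hat v')\in\operatorname{span}\{e^{\pi iz},e^{-\pi iz}\}\quad\text{for } v\in V_j,\ v'\in V_{j+1}.
\end{equation}

Give $V_j$ the norm $\|Fv\|_t$. On $\Gamma$ we have $Fv=FT\Delta^j\hat v$. Together with the maximum principle, this shows that for a unit vector $v$ both $Fv$ and $\hat v$ are bounded, on their whole domains, in terms of $j$, $M$ and $t_2$. Choose unit vectors $v_j^1,v_j^2\in V_j$ with $v_j^2$ at distance $1$ from $\R v_j^1$, and let $\eta_j=\det(v_j^1,v_j^2)$. If $\eta_j\ne0$, then $B=(v_j^1,\,v_j^2/\eta_j)^{-1}$ is a conjugacy, and $G^{-1}=(\hat v_j^1,\,\hat v_j^2/\eta_j)$.

Suppose the lemma is false. Then there is a sequence of pairs $(F,T)$ along which $\eta_j\to0$ for every $j$. Pass to a subsequence such that, locally uniformly and for all $j\in\Z$ and $\nu\in\{1,2\}$,
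$$FT\to K,\qquad\det F\to\delta,\qquad Fv_j^\nu\to f_j^\nu,\qquad\hat v_j^\nu\to\hat f_j^\nu.$$
The matrix $K$ is invertible, and $f_j^\nu=K\Delta^j\hat f_j^\nu$ on $\Gamma$. The maps $f_j^1$, $f_j^2$ are real and independent over $\R$, hence over $\C$. Their determinant vanishes identically. So $f_j^2=\rho_jf_j^1$ for a nonconstant meromorphic function $\rho_j$.

We claim that $\det(f_j^1,f_{j+1}^1)\equiv0$. By \eqref{e.cross}, the products of this function with $1$, $\rho_j$, $\rho_{j+1}$ and $\rho_j\rho_{j+1}$ all lie in the span of $\delta e^{\pm\pi iz}$. If the claim failed, both $\rho_{j+1}$ and $\rho_j\rho_{j+1}$ would be affine functions of $\rho_j$. As $\rho_{j+1}$ is nonconstant, $\rho_j$ would satisfy a quadratic equation with constant coefficients. This is impossible, and the claim follows.

Consequently $f_{2k}^1=\tau_kf_0^1$ for every $k\in\Z$, where $\tau_k$ is a nonzero real periodic meromorphic function on $S_{t_2}$. On $\Gamma$ this reads
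$$\diag(w^k,w^{-k})\,\hat f_{2k}^1=\tau_k\,\hat f_0^1.$$
Suppose that the first coordinate $\phi$ of $\hat f_0^1$ is not identically zero, and let $k>0$. The equation extends $\tau_k$ meromorphically up to $w=0$. By symmetry, $\tau_k$ is a rational function of $w$. Its poles in $|y|\le t$ are among the zeros of a fixed nonzero coordinate of $f_0^1$. Its poles in $y\ge t$, including $w=0$, are among the zeros of $\phi$. Both statements hold with multiplicities, so the degree of $\tau_k$ is bounded independently of $k$. But $\tau_k$ vanishes at $w=0$ to order at least $k-\operatorname{ord}_0\phi$. This is a contradiction for large $k$. If $\phi\equiv0$, use the second coordinate and let $k\to-\infty$.
\end{proof}

We will apply the lemma to a frame $T$ defined on a band $t_1<y<r$. The formula $B=G\Delta^{-j}T^{-1}$ and symmetry then extend $B$ to a conjugacy on $S_r$, and on the band
\begin{equation}\label{e.outer}
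B\cdot A=G_+\,\Delta(\alpha)^{-j}\diag(\mu,\mu^{-1})\,G^{-1}.
\end{equation}

\begin{proposition}\label{p.apriori}
There are constants $C_\omega\ge7$ and $Y_\omega$, depending only on $\omega$, such that:
\begin{enumerate}
\item If $\max(\ell,Y_\omega)\le Y<h$, then $A$ is conjugate on $S_{Y/4}$ to a cocycle that satisfies \eqref{e.bound} on $S_{Y/4}$.
\item If $h=\infty$ and $A$ is a trigonometric polynomial of degree $\omega$, then $A$ is conjugate on $\C$ to an element of $\cP(\alpha,\ell,\omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $0<\alpha<1$. All constants below depend only on $\omega$, and $Y_\omega$ is taken large compared with them. Put $r=Y/2$ in case (a), and $r=\infty$ in case (b). In case (a), Proposition~\ref{p.lyap} allows us to assume that $\|A\|_Y\le e^{DY}$, where $D=2\pi\omega+2\pi+2$.

\smallskip
\emph{Step 1: the scalar equation.} Write $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. After a conjugation by a constant rotation, we have $\|c\|_1\ge1$. Otherwise $b$, $c$ and $(c+d-a-b)/2$ would all be bounded by $1$ on $S_1$. Since $(a+d)^2=(a-d)^2+4+4bc$, this would give $\|A\|_1\le6$, whereas $\|A\|_1\ge e^{L(1)}\ge e^{2\pi}$.

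Let $g=c_+a+d_+c$ be the lower left entry of $A^2$, and put
$$F=\begin{pmatrix}0&1\\c&d\end{pmatrix},\qquad J=F_+AF^{-1}=\begin{pmatrix}0&1\\p&q\end{pmatrix},\qquad p=-\frac{c_+}{c},\quad q=\frac gc.$$
On a line of height $y>0$ where $c$ has no zeros, $J$ has exponent $L(y)$. So on such a line
\begin{equation}\label{e.lower}
e^{2\pi y}\le1+\sup|p|+\sup|q|.
\end{equation}

The function $c$ is $N_1$-tame on $S_r$ for some constant $N_1$; in case (a) this follows from Lemma~\ref{l.tame}. On a line of height in $[1,r)$ at distance at least $1$ from the exceptional heights, we have $|p|\le e^{N_1}$ and $|c|\ge e^{-N_1}$. By \eqref{e.lower}, there is such a line, of bounded height, on which $\sup|g|\ge e^{-N_1}$. In case (a) we also have $\|g\|_Y\le e^{2DY}$, so Lemma~\ref{l.tame} applies to $g$. In both cases, $c$ and $g$ are $N$-tame on $S_r$ for some constant $N$.

Call a height $y\in(0,r)$ \emph{good} if $e^{2\pi y}\ge1+e^N+10e^{3N}$ and $y$ is at distance at least $1$ from the exceptional heights of $c$ and $g$. The other heights in $(0,r)$ are covered by boundedly many intervals of bounded length. On a good line, tameness and \eqref{e.lower} give
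\begin{equation}\label{e.good}
|p|\le e^N,\qquad\sup|q|\le e^{2N}\inf|q|,\qquad\inf|q|\ge10e^N.
\end{equation}

\smallskip
\emph{Step 2: a controlled frame.} On a good line, $J$ preserves the cone $|v_1|\le|v_2|/2$ and $J^{-1}$ preserves the cone $|v_2|\le|v_1|/2$. Each multiplies the larger coordinate by at least $9$ in modulus. Hence these cones contain $FE^u$ and $FE^s$, respectively.

Take a frame $T=(u,s)$. Let $f_1$ be the second coordinate of $Fu$, and let $f_2$ be the first coordinate of $Fs$. These functions are holomorphic on $0<y<r$. On good lines they do not vanish, and
\begin{equation}\label{e.FT}
FT=\begin{pmatrix}m_1f_1&f_2\\f_1&m_2f_2\end{pmatrix},\qquad|m_1|,|m_2|\le\tfrac12,\qquad c=f_1f_2(1-m_1m_2).
\end{equation}
By Rouch\'e's theorem, $f_1f_2$ and $c$ have equally many zeros between any two good lines. So $f_1$ has at most $N$ zeros there.

Choose a bounded integer $y_0$ such that all heights in $[y_0,y_0+3]$ are good. In case (a), choose a good height $r'\ge r-C$. In case (b) all large heights are good, and we put $r'=\infty$. Let $z_1,\dots,z_m$ be the zeros of $f_1$ in $y_0<y<r'$. Then $m\le N$, and their heights exceed $y_0+3$. Put
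$$\chi(z)=\prod_{k=1}^m\big(1-e^{2\pi i(z_k-z)}\big),\qquad\kappa=|c(iy_0)|^{1/2}.$$
Multiply $u$ by $\kappa\chi/f_1$, and divide $s$ by the same function. We obtain a frame on $y_0<y<r'$, still called $T$, for which $f_1=\kappa\chi$.

On the band $\Gamma=\{y_0<y<y_0+2\}$, both $|\chi|$ and $|c|/\kappa^2$ lie between two positive constants. By \eqref{e.FT},
\begin{equation}\label{e.transition}
\|(\kappa^{-1}FT)^{\pm1}\|\le C\quad\text{on }\Gamma.
\end{equation}

On good lines, the multiplier of $T$ is $\mu=(q+pm_1)\chi/\chi_+$. Consider a good line at distance at least $1$ from all the $z_k$. By \eqref{e.good}, on this line $\sup|\mu|\le C\inf|\mu|$. Since $\log|\mu|$ has mean $L(y)$, we get $|\mu|\le Ce^{L(y)}$ there. The line $y=y_0+1$ is of this kind. There is another one above height $Y/4$ in case (a), and there are arbitrarily high ones in case (b). The maximum principle for $e^{2\pi i\omega z}\mu$ gives
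\begin{equation}\label{e.mubound}
|\mu(z)|\le Ce^{\ell+2\pi\omega y}\quad\text{for } y_0+1\le y<r/2.
\end{equation}

\smallskip
\emph{Step 3: the conjugacy.} By \eqref{e.transition}, we can apply Lemma~\ref{l.glue} to $\kappa^{-1}F$ and $T$, with $t=y_0+1$. There are finitely many possible values of $y_0$, so the bound $M'$ depends only on $\omega$. Now \eqref{e.outer} and \eqref{e.mubound} give the required estimate for $B\cdot A$ when $y_0+1\le|y|<r/2$. The maximum principle gives it for $|y|\le y_0+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.normal}}

Exact conjugacy to a polynomial can be read from the multiplier. Call a frame \emph{regular} if $\varphi_k=0$ for all $k<0$ in \eqref{e.mu}.

\begin{proposition}\label{p.regular}
\begin{enumerate}
\item Every $P\in\cP(\alpha,\ell,\omega)$ has a regular frame on $y>0$. The coefficient of $e^{-2\pi i\omega z}$ in $P$ has eigenvalues $0$ and $\lambda$, where $|\lambda|=e^\ell$.
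\item If $A$ has a regular frame $T$ on $0<y<h$, then there is a conjugacy $B$ on $S_h$ such that $B\cdot A\in\cP(\alpha,\ell,\omega)$ and $BT$ extends holomorphically to $y>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The matrix $Q=w^\omega P$ is a polynomial in $w=e^{2\pi iz}$, and $\det Q(0)=0$. Its Lyapunov exponent equals $\ell$ at every height $y>0$, so $Q(0)$ is not nilpotent. For small $w$, the map $Q(w)$ sends all directions that are not close to $\ker Q(0)$ close to the image of $Q(0)$. Hence $E^u$ and $E^s$ tend to this image and this kernel as $w\to0$. They therefore extend to transverse holomorphic line bundles on the disc $|w|<1$. Take a frame over the disc. Then $w^\omega\mu$ is holomorphic and has no zeros there, and its value at $0$ is $\tr Q(0)$. Both claims follow from \eqref{e.mu}.

(b) Apply Lemma~\ref{l.glue} with $F=I$ and any $0<t_1<t<t_2<h$. Since $T$ is regular, the right side of \eqref{e.outer} is holomorphic on $y>t_1$. It is $O(e^{2\pi\omega y})$ as $y\to+\infty$, and its exponent is $\ell+2\pi\omega y$. So $B\cdot A$ is a trigonometric polynomial of degree $\omega$, of type $(\ell,\omega)$ on $\C$. Also, $BT=G\Delta^{-j}$ extends to $y>0$. It remains to compose $B$ with the entire conjugacy given by Proposition~\ref{p.apriori}(b).
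\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.normal}]
(a) Fix $r<h$, and let $X_r$ be the closure, for $\|\cdot\|_r$, of the conjugacy class of $A$ on $S_r$. This set is invariant under conjugacies defined on wider strips. By repeated use of Lemma~\ref{l.double}, it contains cocycles of type $(\ell,\omega)$ on arbitrarily wide strips. By Proposition~\ref{p.apriori}(a), these cocycles can be taken to satisfy \eqref{e.bound}. By Montel's theorem and (F3), the compact set $X_r\cap\cP(\alpha,\ell,\omega)$ is nonempty. These sets decrease as $r$ increases to $h$, so they have a common element.

(b) Take any frame $T$. The series
$$\psi(z)=\sum_{k<0}\frac{\varphi_k}{e^{2\pi ik\alpha}-1}\,e^{2\pi ikz}$$
converges for $y<h-\beta(\alpha)/2\pi$. The frame $T\diag(e^\psi,e^{-\psi})$ has multiplier $\mu e^{\psi-\psi_+}$, so it is regular. Now apply Proposition~\ref{p.regular}(b) on $S_{h-\beta(\alpha)/2\pi}$.
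\end{proof}

\begin{remark}\label{r.sharp}
If $\beta(\alpha)>2\pi h$, exact conjugacy can fail on every strip. Let $A=R_{\omega z+\vartheta(z)}$, where $\vartheta(z)=\sum_{k\ne0}e^{-2\pi h|k|}e^{2\pi ikz}$. This cocycle has type $(0,\omega)$ on $S_h$, and it has a constant frame with $|\varphi_k|=2\pi e^{-2\pi h|k|}$. Suppose it is conjugate near $\R$ to some $P\in\cP(\alpha,0,\omega)$. Comparison with a regular frame of $P$ gives $\varphi_k=(e^{2\pi ik\alpha}-1)\psi_k$ for $k<0$, where $\sum\psi_ke^{2\pi ikz}$ converges for small $y>0$. These $\psi_k$ are bounded, which forces $\beta(\alpha)\le2\pi h$. \closeremark
\end{remark}

For acceleration one, the models can be written down.

\begin{corollary}\label{c.one}
When $\omega=1$, the polynomial in Theorem~\ref{t.normal} is, up to a constant conjugacy, either an almost Mathieu cocycle
$$\begin{pmatrix}E-2e^\ell\cos2\pi(z-x_0)&\mp1\\\pm1&0\end{pmatrix}$$
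or a product $Me^{\pi zJ_1}e^{\pi zJ_2}$, where $M,J_1,J_2\in\SL(2,\R)$ and $J_1^2=J_2^2=-I$.
\end{corollary}

\begin{proof}
Let $Q_0$ be the coefficient of $e^{-2\pi iz}$ in the polynomial $P$. If its kernel and image are both real lines, we may assume $Q_0=\diag(\lambda,0)$. Then only the upper left entry of $P$ is nonconstant, and $\det P=1$ leads to the first form.

If the kernel is not real, it is the $i$-eigenspace of a real matrix $J_2$ with $J_2^2=-I$. Then $Pe^{-\pi zJ_2}=M(\cos\pi z\,I+\sin\pi z\,J_1)$ with $M$, $J_1$ real. Taking determinants gives $\det M=\det J_1=1$ and $\tr J_1=0$, which is the second form. If the image is not real, argue with the transpose of $P$.
\end{proof}

\section{Renormalization properties}\label{s.renorm}

\subsection{Renormalization of conjugacy classes}

We use the renormalization of \cite{AK1}, written in terms of monodromy matrices as in \cite{BF}. Let $A$ be a cocycle on $S_h$ over $\alpha$. A \emph{fundamental solution} on $S_r$ is a real holomorphic map $\Psi\colon S_r\to\SL(2,\C)$ with $\Psi_+=\pm A\Psi$. One exists for each $r<h$. Indeed, apply Lemma~\ref{l.factor} with $Y=r$, $\tau=\alpha$, $\Phi=A$ and a metric $H$ built by a partition of unity, and take $\Psi=W^{-1}R_{\theta z/\alpha}$.

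The corresponding \emph{renormalization} of $A$ is
\begin{equation}\label{e.renorm}
A'(z)=\Psi(\alpha z+1)^{-1}\Psi(\alpha z).
\end{equation}
It is a cocycle on $S_{r/\alpha}$ over $1/\alpha$. Replacing $(A,\Psi)$ by $(B\cdot A,B\Psi)$ does not change $A'$. The other fundamental solutions of $A$ are the maps $\Psi(z)B(z/\alpha)^{-1}$ with $B$ a conjugacy, and they produce the cocycles $B\cdot A'$. Thus renormalization acts on conjugacy classes.

Let $\alpha_0=\alpha\in(0,1)$, and let $\alpha_{n+1}$ be the fractional part of $1/\alpha_n$. Put $\gamma_n=\alpha_0\cdots\alpha_{n-1}$, which tends to $0$ exponentially. For $r<h/\gamma_n$, renormalizing $n$ times the restriction of $A$ to $S_{\gamma_nr}$ gives a conjugacy class of cocycles on $S_r$ over $\alpha_n$. We denote this class by $\cR_r^n(A)$.

\subsection{Existence of the critical attractor}

For $\omega\ge1$, define
$$\cK_\omega(\alpha)=\cP(\alpha,0,\omega).$$
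These compact sets all lie in one bounded subset of the space of trigonometric polynomials of degree $\omega$. They contain the Schr\"odinger cocycles with potential $2\cos2\pi\omega x$ and energy in the spectrum, whose exponents are computed in \cite{Av2}.

\begin{theorem}\label{t.attractor}
Let $\alpha\in(0,1)$ be irrational and let $\omega\ge1$.
\begin{enumerate}
\item \emph{(Invariance.)} Every element of $\cK_\omega(\alpha_0)$ has a renormalization in $\cK_\omega(\alpha_1)$, given by an entire fundamental solution. Every element of $\cK_\omega(\alpha_1)$ arises in this way.

\item \emph{(Attraction.)} Let $A$ have type $(0,\omega)$ on $S_h$. There are $P_n\in\cK_\omega(\alpha_n)$, each a renormalization of the previous one, such that
$$\inf\big\{\|A_n-P_n\|_r:\ A_n\in\cR_r^n(A)\big\}=0\quad\text{whenever } r<h/\gamma_n.$$
If $\beta(\alpha)<2\pi h$, there is also such a sequence with $P_n\in\cR_r^n(A)$ whenever $r<(h-\beta(\alpha)/2\pi)/\gamma_n$; for this sequence only the smaller range of $r$ is asserted.

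\item \emph{(Basin.)} Let $A$ be any cocycle over $\alpha$. Then $A$ is critical with acceleration $\omega$ if and only if, for every $r>0$, the $\|\cdot\|_r$-distance between $\cR_r^n(A)$ and $\cK_\omega(\alpha_n)$ tends to $0$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

Avila \cite{Av1} predicted that the renormalization of critical cocycles is governed by a nontrivial attractor, whose basin is the critical locus. Theorem~\ref{t.attractor} confirms this for all irrational frequencies, with one attractor for each acceleration.

Avila and Krikorian \cite{AK1,AK2} proved convergence of renormalization for cocycles that are $L^2$-conjugate to rotations. For general critical cocycles, we know of no earlier proof even of precompactness. Buslaev and Fedotov \cite[Theorem~1.6]{BF} showed, under a nondegeneracy condition, that a family of complex trigonometric polynomials of fixed degree is preserved by \eqref{e.renorm}. Part (a) is a real and unconditional counterpart of their result, with uniform bounds. For the golden mean, Koch found a periodic orbit of renormalization by a computer-assisted proof \cite{K1}, and proved universality near the almost Mathieu family in a class with an additional symmetry \cite{K2}.

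\begin{remark}
Theorem~\ref{t.attractor} concerns conjugacy classes. It does not assert convergence for operators on commuting pairs that normalize by constant matrices only, such as the one in \cite{K1}. We also leave open whether the dynamics on the attractor is hyperbolic. \closeremark
\end{remark}

\subsection{Proofs}

We first record two standard properties of \eqref{e.renorm}.

\begin{lemma}\label{l.renorm}
\begin{enumerate}
\item $L_{A'}(y)=L_A(\alpha y)/\alpha$. In particular, renormalization takes type $(\ell,\omega)$ on $S_r$ to type $(\ell/\alpha,\omega)$ on $S_{r/\alpha}$.
\item Let $P'$ be the renormalization of $P$ given by an entire fundamental solution. If $\|A_k-P\|_r\to0$, where $r<\infty$, then for large $k$ there are renormalizations $A_k'$ of $A_k$ with $\|A_k'-P'\|_{r/\alpha}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z$, $z'$ have the same height and real parts in $[0,1+\alpha]$. If $z+n\alpha=z'+m$ with $n,m\in\Z$, then
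$$A^n(z)=\pm\Psi(z')\,\big[(A')^m(z'/\alpha)\big]^{-1}\,\Psi(z)^{-1}.$$
At a fixed height the outer factors are bounded, and $|m-n\alpha|\le1+\alpha$. Each pair $(z,n)$ occurs in such a relation, and so does each pair $(z',m)$. Take suprema and growth rates.

(b) Let $\Psi$ be the solution. We may assume $\Psi_+=P\Psi$. Consider the Banach spaces of bounded real holomorphic traceless matrix functions on the rectangles $S_r\cap\{-\alpha/4<x<5\alpha/4\}$ and $S_r\cap\{|x|<\alpha/4\}$. Near $0$, the map $X\mapsto\log(e^{X_+}e^{-X})$ sends the first space to the second, and its derivative at $0$ is $X\mapsto X_+-X$. This derivative is onto: the equation is an additive Cousin problem on the annulus $S_r/\alpha\Z$, which is solved with bounds by a partition of unity and the Cauchy transform.

So the map is open at $0$, and there are $X_k\to0$ with $e^{(X_k)_+}e^{-X_k}=\Psi_+^{-1}A_k\Psi$ on the smaller rectangle. The difference equation extends $\Psi e^{X_k}$ to a fundamental solution of $A_k$ on $S_r$. These solutions converge to $\Psi$ uniformly on bounded subsets of $S_r$, and the claim follows from \eqref{e.renorm}.
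\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.attractor}]
(a) The following construction works for any irrational $\alpha>0$. Let $P\in\cK_\omega(\alpha)$, and let $T$ be a regular frame of $P$ on $y>0$, with multiplier \eqref{e.mu}. As in \cite{BF}, we begin with Bloch solutions on the upper half-plane.

For $k\ge1$, let $l_k\ge0$ be the integer nearest to $k\alpha$, and set
$$\psi_k(z)=\frac{e^{2\pi ikz}-e^{2\pi il_kz/\alpha}}{e^{2\pi ik\alpha}-1}.$$
Then $\psi_k(z+\alpha)-\psi_k(z)=e^{2\pi ikz}$. The denominator has modulus at least $4|k\alpha-l_k|$, so $e^{-2\pi ikz}\psi_k(z)$ is bounded on compact sets, uniformly in $k$. Let $\psi_0$ be a quadratic polynomial with $\psi_0(z+\alpha)-\psi_0(z)=\log\lambda-2\pi i\omega z$. Then $\psi=\psi_0+\sum_{k\ge1}\varphi_k\psi_k$ is holomorphic on $y>0$, and
$$\Theta=T\diag(e^\psi,e^{-\psi})\quad\text{satisfies}\quad\Theta_+=P\Theta.$$

Let $\Psi$ be a fundamental solution on $S_1$ with $\Psi_+=P\Psi$, and let $A'$ be the corresponding renormalization. By Lemma~\ref{l.renorm}(a), it has type $(0,\omega)$ on $S_{1/\alpha}$. The map $T'(z)=\Psi(\alpha z)^{-1}\Theta(\alpha z)$ is periodic on $0<y<1/\alpha$, and
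$$T'(z+1/\alpha)^{-1}A'(z)T'(z)=\diag(1/\mu',\mu'),\qquad\log\mu'(z)=\psi(\alpha z+1)-\psi(\alpha z).$$
The term $\psi_0$ contributes $-2\pi i\omega z$ plus a constant to $\log\mu'$. Each $\psi_k$ with $k\ge1$ contributes a multiple of $e^{2\pi il_kz}$. So $T'R_{1/4}$ is a regular frame of $A'$.

Proposition~\ref{p.regular}(b) now gives a conjugacy $B$ such that $B\cdot A'\in\cK_\omega(1/\alpha)$ and $BT'$ extends to $y>0$. The cocycle $B\cdot A'$ comes from the fundamental solution
$$\Psi(z)B(z/\alpha)^{-1}=\Theta(z)\,\big[(BT')(z/\alpha)\big]^{-1}.$$
The right side is holomorphic on $y>0$. By symmetry, this solution is entire.

Conversely, let $P'\in\cK_\omega(\alpha_1)$, and view it as a cocycle over $1/\alpha$. The construction gives an entire fundamental solution $\Psi'$ of $P'$ whose renormalization $P$ lies in $\cK_\omega(\alpha)$. Then $\Psi'(z/\alpha)^{-1}$ is a fundamental solution of $P$, and the renormalization it defines is $P'$.

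\smallskip
(b) Take $P_0$ from Theorem~\ref{t.normal}(a), and obtain $P_1,P_2,\dots$ from part (a). The first assertion follows by induction from Lemma~\ref{l.renorm}(b). For the second, take $P_0$ from Theorem~\ref{t.normal}(b) instead.

\smallskip
(c) One implication is contained in (b). For the other, let $A$ have type $(\ell,\omega')$ on some strip. By Lemma~\ref{l.renorm}(a), for fixed $r$ and large $n$, the elements of $\cR_r^n(A)$ have type $(\ell/\gamma_n,\omega')$ on $S_r$. By hypothesis and \eqref{e.bound}, we can choose such elements bounded independently of $n$. Hence $\ell=0$.

As $y\to+\infty$, the matrix $e^{2\pi i\omega z}P(z)$ converges to a constant matrix, uniformly over all $P\in\bigcup_n\cK_\omega(\alpha_n)$. By Proposition~\ref{p.regular}(a), these limits belong to a compact set of matrices having one zero eigenvalue and one eigenvalue of modulus $1$. Any continuous matrix cocycle close enough to such a matrix preserves a narrow cone around its image, and so has top exponent in $(-1,1)$.

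Fix a large $y\ge1$ and $r>y$. For large $n$, the hypothesis then provides $A_n\in\cR_r^n(A)$ with $|L_{A_n}(y)-2\pi\omega y|<1$. Since $L_{A_n}(y)=2\pi\omega'y$, we conclude that $\omega'=\omega$.
\end{proof}

\end{document}
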